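\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\spn}{spn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\setlist[enumerate]{leftmargin=*,label={\rm(\arabic*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\title{The local-global threshold for ternary quadratic lattice cosets}
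\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the size at which a positive definite ternary lattice coset begins to obey the local-global principle. Scale the coset so that the differences of its values generate $\Z$, and let $D$ be its discriminant. Among the locally represented numbers which exceed its minimum by at most $X$, we show that almost all are represented if $X\ge D^{1+\eps}$, and almost none if $D^{1/4+\eps}\le X\le D^{1-\eps}$. There is no hypothesis on the conductor, the level, or the shape of the coset. The main step is a uniform mean square bound for the cuspidal part of the theta series. It also gives strong approximation with the optimal exponent for almost all values, and the true exponent of the Petersson norm for every ternary lattice. We furthermore prove that there are only finitely many regular ternary cosets up to similarity, with no bound assumed on the conductor.
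\end{abstract}
\maketitle

\section{Introduction and statement of results}

In this paper, we ask how large a number has to be before a ternary lattice coset can be expected to represent it. Let $V$ be a three-dimensional positive definite quadratic space over $\Q$, with bilinear form $B$ and $Q(x)=B(x,x)$. Let $L$ be a lattice on $V$ and let $\nu\in V$. The values of $Q$ on the {\em lattice coset} $\cC=L+\nu$ are those of a quadratic polynomial in three integer variables. Ternary forms, forms with congruence conditions, and sums of three polygonal numbers are all covered in this way. The {\em conductor} of $\cC$ is the least $a\in\N$ with $a\nu\in L$. With $e(z):=e^{2\pi iz}$, put
\[
r(n,\cC):=|\{x\in\cC:Q(x)=n\}|,\qquad \Theta_\cC(z):=\sum_n r(n,\cC)e(nz).
\]
This modular form of weight $3/2$ splits as
\begin{equation}\label{eq:split}
\Theta_\cC=E_\cC+U_\cC+f_\cC
\end{equation}
into an Eisenstein series, a combination of unary theta functions, and a cusp form orthogonal to the latter. Extending Schulze-Pillot's theorem for lattices, Kane and Kim \cite{KK} proved that $E_\cC$ and $E_\cC+U_\cC$ are the averages of the theta series over the proper genus and the proper spinor genus. We denote their coefficients by $r(n,\gen\cC)$ and $r(n,\spn^+\cC)$.

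Combined with Duke's bound \cite{Duke88}, the splitting shows that a fixed coset represents every large locally represented $n$ which avoids finitely many square classes and has bounded divisibility at finitely many primes (see \cite{DSP,KK}). It does not say what ``large'' means in terms of $\cC$. For a lattice of discriminant $D$ and square-free $n$, Duke \cite{Duke05} showed that $n\gg D^{337}$ suffices. Blomer \cite{Blomer} and Waibel \cite{Waibel} obtained much better uniform results by bounding the Petersson norm of the cuspidal part, but the exponents remain well above $1$. On the other hand, $\cC$ has about $X^{3/2}D^{-1/2}$ points with $Q(x)\le X$ when $X$ is large, which suggests that the transition takes place at $X=D$.

We prove that, for almost all $n$, this prediction is correct for every ternary coset. Call $\cC$ {\em normalized} if the differences $Q(x)-Q(y)$ with $x,y\in\cC$ generate $\Z$. Each coset becomes normalized after $Q$ is multiplied by a unique positive rational number. The {\em discriminant} $D$ is the determinant of a Gram matrix of $B$ on $L$. A rational number $n>0$ is {\em admissible} if it is represented by $\cC_p=L_p+\nu$ for every prime $p$, and it is an {\em exception} if it is admissible and $r(n,\cC)=0$. Put $m:=\min Q(\cC)$. Let $\cA(X)$ be the number of admissible $n\in(m,m+X]$, and let $\cR(X)$ be the number of those which $\cC$ represents.

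\begin{theorem}\label{thm:main}
Let $\cC$ be a normalized ternary coset of discriminant $D$, and let $X\ge1$ and $\eps>0$. The following hold, with implied constants depending only on $\eps$.
\begin{enumerate}
\item We have (Corollary \ref{cor:variance})
\[
\sum_{0<n\le X}\big(r(n,\cC)-r(n,\gen\cC)\big)^2\ll (DX)^\eps\left(\frac{X^{3/2}}{\sqrt D}+X\right).
\]
\item There are $O((DX)^{1/2+\eps})$ exceptions $n\le X$. If $X\ge D$, then (Corollary \ref{cor:above})
\[
\cR(X)=\left(1+O\big(X^\eps\sqrt{D/X}\big)\right)\cA(X).
\]
\item If $D\ge2$ and $D^{1/4+\eps}\le X\le D^{1-\eps}$, then (Theorem \ref{thm:below})
\[
\cR(X)\ll(\log D)^{-1/2+\eps}\cA(X).
\]
\end{enumerate}
\end{theorem}

The direction of the representing vector may be prescribed as well.

\begin{theorem}\label{thm:caps}
Suppose that all differences of values of $\cC$ are integers. Let $\xi_0\in V\otimes\R$ be a unit vector, $0<\eta\le1$, and $X\ge1$. Then all but $O_\eps(\eta^{-2}(DX)^{1/2+\eps})$ admissible $n\le X$ are of the form $Q(x)$ for some $x\in\cC$ making an angle at most $\eta$ with $\xi_0$.
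\end{theorem}

A coset is {\em regular} if it has no exceptions, and {\em spinor regular} if it represents every $n$ with $r(n,\spn^+\cC)>0$. The lower side of the threshold gives a finiteness theorem.

\begin{theorem}\label{thm:finite}
For each $\eps>0$ there is an effective $D_0$ such that every normalized ternary coset with $D\ge D_0$ has at least $D^{1-\eps}$ exceptions $n>m$ with $r(n,\spn^+\cC)>0$. In particular, over all conductors together, only finitely many similarity classes of ternary cosets are regular, are spinor regular, or have $f_\cC=0$.
\end{theorem}

Finally, put $g_\cC:=U_\cC+f_\cC$. Let $\|g_\cC\|^2$ be the mean value of $y^{3/2}|g_\cC(x+iy)|^2$ for the hyperbolic measure, on any modular curve on which this function is defined.

\begin{theorem}\label{thm:norm}
Every normalized ternary coset satisfies $\|g_\cC\|^2\ll_\eps D^{-1/2+\eps}$. For normalized ternary lattices, $\|g_L\|^2=D^{-1/2+o(1)}$ as $D\to\infty$.
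\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item For $X\ge D$, Theorem \ref{thm:main} (1) says that the error in Siegel's formula is on average at most the square root of the expected size $\sqrt{X/D}$ of the main term, up to $X^\eps$. The exponent $1/2$ in part (3) is best possible, by Landau's theorem on sums of two squares applied to $x^2+y^2+Dz^2$. Our results concern almost all $n$. They do not bound the largest exception, and a coset may have infinitely many exceptions.

\item Take the coset $c\Z^3+b$, with $b\in\Z^3$ primitive modulo $c$, and $Q=(x^2+y^2+z^2)/c$. Here $D=c^3$. Theorem \ref{thm:caps} shows that once $X\ge(c/\eta)^{4+\eps}$, almost all locally represented integers up to $X$ are sums of three squares in the class $b$ modulo $c$ and in any given cap of radius $\eta$. The exponent $4$ cannot be lowered, since an integer $n$ has $O(n^{1/2+\eps})$ representations and there are about $(c/\eta)^2$ classes and caps to be met. Sardari \cite{Sardari} obtained optimal strong approximation in five or more variables. In three variables, \cite{BRS,EMV,HR} fix $n$ and average over the cap or the class, while Wooley \cite{Wooley} treats a thin equatorial band for almost all $n$.

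\item For lattices, the growth of the number of exceptions with $D$ and the resulting finiteness of regular forms go back to Watson \cite{Watson}. Spinor regular lattices were treated by Chan and Earnest \cite{CE}. For cosets, finiteness was known for each fixed conductor by Chan and Ricci \cite{CR}, following Chan and Oh \cite{CO}, and for weighted sums of three polygonal numbers \cite{HK,Kim}. Section \ref{sec:below} follows Watson's plan of comparing a count of admissible numbers with a count of lattice points. Character sums and inert primes are also used for this purpose in \cite{CO,CR}.

\item The only ineffective input is Siegel's lower bound for $L(1,\chi)$. It is not needed for Theorem \ref{thm:main} (1) and (3) or for Theorem \ref{thm:finite}. It may be replaced by the recent exclusion of Landau--Siegel zeros \cite{OpenAI,Guo}, but nothing here depends on that work.
\end{enumerate}
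\end{remarks}

The proof of Theorem \ref{thm:main} (1) uses no bounds for coefficients of cusp forms. It takes the form of Linnik's dispersion method \cite{Linnik}, and starts from the classical observation that the equation $Q(x+u)=Q(x)$ is linear in $x$. Summing over $x$ leaves sums over a family of sublattices of $L$ which generalize those in Watson's transformations. We order them by a height $h(q)$ adapted to the coset, rather than by the modulus $q$. Sublattices of small height are dense enough for Poisson summation. Those of large height have few short vectors, because $2Q$ is positive and divisible by $q$ on them. This is what makes the estimate independent of the conductor. Divisibility was used to control successive minima of ternary lattices by Blomer and Michel \cite{BM}, and upper bounds for pairs of vectors of equal norm in certain ternary lattices appear in work of Khayutin, Nelson, and Steiner \cite{KNS}. Here we need an asymptotic formula. The approximation to $r(n,\cC)$ which it provides is an invariant of the genus, so averaging over the genus replaces it with $r(n,\gen\cC)$ at no cost.

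The remaining sections are arranged in the following way. Section \ref{sec:prelim} collects notation and known results. In Section \ref{sec:structure} we study the sublattices and subcosets attached to $\cC$. The mean square bound is proved in Section \ref{sec:variance}. Sections \ref{sec:above} and \ref{sec:below} treat the two sides of the threshold, and Section \ref{sec:norm} deals with the Petersson norm.

\section{Preliminaries}\label{sec:prelim}

We write $|x|=Q(x)^{1/2}$ and give $V\otimes\R$ the corresponding volume, so that $\covol L=\sqrt D$. The successive minima $\lambda_i$ of a lattice are lengths. The arithmetic functions $\tau$, $\omega$, $\varphi$, $\mu$ have their usual meanings, and $\sum_b^*$ runs over the reduced residues modulo $q$. The value of $\eps$ may change from line to line.

\subsection{Cosets with integral differences}
Throughout, $\cC$ has {\em integral differences}, meaning that $Q(\cC)\subseteq\kappa+\Z$ with $\kappa:=Q(\nu)$. Every admissible number lies in $\kappa+\Z$, and sums over $n$ run over the positive elements of this set. Put $L^+:=L+\Z\nu$ and $N:=64D$. The numbers $2B(u,u')$ with $u,u'\in L$ are second differences of $Q$ on $\cC$, and $4B(u,\nu)=2(Q(\nu+u)-\kappa)-2Q(u)$. Hence
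\begin{equation}\label{eq:integral}
2B(L,L)\subseteq\Z\quad\text{and}\quad 4B(L,L^+)\subseteq\Z.
\end{equation}
These pairings have determinants $N/8$ and $N/a$. In particular $8\mid N$, $a\mid N$, and $2a^2\kappa\in\Z$, and every non-zero $u\in L$ has $Q(u)\ge1/2$. For $p\nmid N$, the coset $\cC_p=L_p$ is unimodular and represents all of $\Z_p$.

\subsection{Theta series and local densities}
With $\vol L_p=1$, define
\[
\sigma_p(n):=\lim_{j\to\infty}p^j\vol\{x\in\cC_p:Q(x)-n\in p^j\Z_p\},\qquad \fS(n):=\prod_p\sigma_p(n).
\]
The first part of the next proposition is Siegel's formula for cosets \cite{vdB,Shimura}. The other two are Proposition 2.3, Theorem 1.1, and Theorem 5.6 (with its proof) of \cite{KK}, applied to the coset $aL+a\nu$ and the form $2Q$.

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item We have $r(n,\gen\cC)=2\pi\sqrt{n/D}\,\fS(n)$.
\item The function $g_\cC(2a^2z)$ is a cusp form of weight $3/2$ on $\Gamma_1(N^3)$.
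\item We have $r(n,\spn^+\cC)=r(n,\gen\cC)$ unless $2a^2n=tj^2$ with $t\mid N$ and $j\in\N$.
\end{enumerate}
\end{proposition}

Let $p\nmid N$. Then $\sigma_p(n)=1+\big(\frac{-nD}{p}\big)p^{-1}$ if $n\in\Z_p^\times$, and $\sigma_p(n)\ge1-p^{-2}$ otherwise. Siegel's bound $L(1,\chi)\gg_\eps q^{-\eps}$ for real non-principal $\chi$ modulo $q$ therefore gives
\begin{equation}\label{eq:siegel}
\prod_{p\nmid N}\sigma_p(n)\gg(NX)^{-\eps}\qquad(0<n\le X,\ X\ge1).
\end{equation}

\subsection{Counting lattice points}
In the next two lemmas, $\Lambda$ is a full lattice in a Euclidean space of dimension $k\le3$.

\begin{lemma}\label{lem:count}
Let $\mathcal K$ be a symmetric convex body contained in the ball $|x|\le U$.
\begin{enumerate}
\item If $k=3$ and $\lambda_1\ge\alpha>0$, then $\lambda_3\ll\alpha^{-2}\covol\Lambda$, and $\mathcal K$ contains $O(\vol\mathcal K/\covol\Lambda+U^2/\alpha^2)$ non-zero vectors of $\Lambda$.
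\item If $k=2$, then $\mathcal K$ contains $O(1+\vol\mathcal K/\covol\Lambda)$ primitive vectors of $\Lambda$.
\item If $m_0$ is the minimum of $|x|^2$ on a translate of $\Lambda$, then this translate has $O(\prod_i(1+U/\lambda_i))$ points with $|x|^2\le m_0+U^2$. In particular, the same bound holds in any ball of radius $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bound for $\lambda_3$ is Minkowski's second theorem. If $\Lambda\cap\mathcal K$ spans the space, then it has $O(\vol\mathcal K/\covol\Lambda)$ elements by Blichfeldt's inequality. Suppose that it does not. In (1) its points then form an $\alpha$-separated subset of a disc of radius $U$, and none is non-zero unless $U\ge\alpha$. In (2) at most two of its points are primitive.

For (3), take a basis with $|e_i|=\lambda_i$, and slice the translate by hyperplanes parallel to $e_1,\dots,e_{k-1}$. Their spacing is $\asymp\lambda_k$ and $m_0\ll\lambda_k^2$, so $O(1+U/\lambda_k)$ slices contribute. The minimum of $|x|^2$ on each slice is at least $m_0$, and the claim follows by induction on $k$.
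\end{proof}

\begin{lemma}\label{lem:poisson}
Let $F$ be smooth and compactly supported, and suppose that its derivatives of order $j$ have $L^1$-norm $O_j(I\ell^{-j})$ for all $j$. If $\lambda_k\ll\ell/T$, then for every $v$ and every integer $j>3$,
\[
\sum_{x\in\Lambda+v}F(x)=\frac1{\covol\Lambda}\left(\int F+O_j(IT^{-j})\right).
\]
\end{lemma}
\begin{proof}
A non-zero vector $\xi$ of the dual lattice has $|\xi|\ge1/\lambda_k\gg T/\ell$, and $\widehat F(\xi)\ll I(\ell|\xi|)^{-j}$. Now apply Poisson summation.
\end{proof}

\subsection{Quadratic polynomials modulo $p$}
Let $p$ be odd, and let $\psi\in\mathbb F_p[z_1,z_2,z_3]$ be non-constant of degree at most $2$. After an affine change of variables, either $\psi=z_3+\psi_0(z_1,z_2)$, or $\psi=b+\psi_0$ with $\psi_0$ a non-degenerate quadratic form in one, two, or three variables. We say that $\psi$ has {\em rank one} if it becomes $b+cz_1^2$.

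\begin{lemma}\label{lem:modp}\leavevmode
\begin{enumerate}
\item If $\psi$ has a non-singular zero, then it has at least $p^2-p$ of them.
\item There is a $b$ such that $\psi$ takes every value $j\ne b$ at a non-singular point, except that in rank one we must also prescribe the Legendre symbol $\big(\frac{j-b}p\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case each value is taken at $p^2$ non-singular points. In the second, a value $j\ne b$ is taken at $p^2\pm p$ non-singular points, or at $\big(1+\big(\frac{c(j-b)}p\big)\big)p^2$ of them in rank one. The value $b$ is taken at $0$, $2p(p-1)$, or $p^2-1$ non-singular points.
\end{proof}

\section{Sublattices and subcosets attached to a coset}\label{sec:structure}

This section contains the algebraic and local lemmas on which the later estimates rest.

\subsection{Periods of $Q$ modulo $q$}
Let $\cC$ be normalized. For $u\in L$ put $c(u):=Q(\nu+u)-\kappa\in\Z$, so that
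\begin{equation}\label{eq:linear}
Q(x+u)-Q(x)=c(u)+2B(u,x-\nu)\qquad(x\in\cC).
\end{equation}
For $q\in\N$ and $k\mid q$, define
\begin{gather*}
L_q:=\{u\in L:2B(u,L)\subseteq q\Z\},\qquad L_{q,k}:=\{u\in L_q:k\mid c(u)\},\\
\Lambda_q:=\{u\in L:4B(u,L^+)\subseteq q\Z\}.
\end{gather*}
In this subsection and in Section \ref{sec:variance}, subscripts on $L$ have this meaning and do not denote localization. The map $c$ is additive modulo $q$ on $L_q$, so $L_{q,k}$ is a lattice. By \eqref{eq:linear}, $Q$ is constant modulo $q$ on each coset of $L_{q,q}$ in $\cC$. We always write $q=q_1q_2$ with $q_1=\gcd(q,N)$, and we define the {\em height}
\[
h(q):=\frac{q_2\,[L:\Lambda_{q_1}]}{q_1}.
\]

\begin{lemma}\label{lem:height}
For $k\mid q$ and $Y>0$, we have the following.
\begin{enumerate}
\item $h(q)\ge q_2/4$, and every non-zero $u\in L_q$ has $Q(u)\ge q_1q_2^2/2$.
\item $\lambda_3(L_{q,k})\ll\sqrt D\,h(q)$.
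\item $k/[L:L_{q,k}]\le1/(q_2h(q))$.
\item $\sum_{h(q)>Y}1/(q_2h(q))\le2\tau(N)/Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n_1\mid n_2\mid n_3$ be the elementary divisors of one of the pairings in \eqref{eq:integral}. In a suitable basis of $L$, the corresponding lattice $L_q$ or $\Lambda_q$ is $\bigoplus_i(q/\gcd(q,n_i))\Z e_i$. Since $n_i\mid N$, we obtain $L_q=q_2L_{q_1}$ and $\Lambda_q=q_2\Lambda_{q_1}$.

(1) For the second pairing, $n_1$ divides $4B(u,2x+u)=4(Q(x+u)-Q(x))$ for all $u\in L$ and $x\in\cC$. As $\cC$ is normalized, $n_1\mid4$, and so $[L:\Lambda_{q_1}]\ge q_1/4$. The other claim holds because $2Q(L_{q_1})\subseteq q_1\Z$.

(2) Since $c(2u)=4B(u,\nu)+4B(u,u)$, we have $2\Lambda_q\subseteq L_{q,q}\subseteq L_{q,k}$. Non-zero vectors of $\Lambda_{q_1}$ have $Q\ge q_1/4$, so Lemma \ref{lem:count} (1) gives $\lambda_3(\Lambda_{q_1})\ll\sqrt D[L:\Lambda_{q_1}]/q_1$.

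(3) Since $4B(u,\nu)=2c(u)-2B(u,u)$, we have $L_{q,q}\subseteq\Lambda_q$. Moreover $[L_{q,k}:L_{q,q}]\le q/k$. Hence $k/[L:L_{q,k}]\le q/[L:\Lambda_q]=1/(q_2h(q))$.

(4) For fixed $q_1\mid N$, write $h(q)=q_2h_1$. The sum over $q_2$ is at most $\sum_{q_2>Y/h_1}1/(q_2^2h_1)\le2/Y$.
\end{proof}

For $u\in L\setminus\{0\}$, let $d(u)$ be the positive generator of $2B(u,L)$. Let $G(b/q)$ be the mean value on $\cC$ of the periodic function $e(b(Q(x)-\kappa)/q)$. Put $\gamma(q):=\sum_b^*|G(b/q)|^2$ and
\begin{equation}\label{eq:phi}
\phi_q(u):=1_{L_q}(u)\sideset{}{^*}\sum_b e\Big(\frac{b\,c(u)}q\Big)=\sum_{k\mid q}\mu(q/k)\,k\,1_{L_{q,k}}(u).
\end{equation}

\begin{lemma}\label{lem:gauss}
For $u\ne0$, the sum $\sum_q\phi_q(u)$ equals $d(u)$ if $d(u)\mid c(u)$, and it vanishes otherwise. The mean value of $\phi_q$ on $L$ is $\gamma(q)$, and $\gamma(q)\le1/(q_2h(q))$.
\end{lemma}
\begin{proof}
We have $u\in L_q$ if and only if $q\mid d(u)$. Thus $\sum_q\phi_q(u)$ is the sum of $e(b\,c(u)/d(u))$ over all $b$ modulo $d(u)$. Next let $\gcd(b,q)=1$. Averaging over $x$ in \eqref{eq:linear} shows that $|G(b/q)|^2$ is the mean value of $1_{L_q}(u)e(b\,c(u)/q)$ on $L$. This is $1/[L:L_{q,q}]$ if $L_q=L_{q,q}$, and $0$ otherwise. Lemma \ref{lem:height} (3) with $k=q$ finishes the proof.
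\end{proof}

\subsection{Subcosets with large local densities}
An admissible number may have a small singular series. We remove this difficulty by passing to a subcoset and rescaling, in the manner of Watson's transformations.

\begin{proposition}\label{prop:subcosets}
Let $X\ge1$. There is a family of $O((NX)^\eps)$ pairs $(\cC',k)$, where $\cC'=L'+\nu'\subseteq\cC$ and $k\le2N^3X$ is a positive integer, with the following properties.
\begin{enumerate}
\item The form $Q/k$ has integral differences on $\cC'$, and $[L:L']\le2k^2$.
\item For each admissible $n\le X$ there is a pair such that $n/k$ is admissible for $(\cC',Q/k)$, with singular series $\fS'\gg(NX)^{-\eps}$.
\end{enumerate}
Consequently, for every $K\ge1$,
\begin{equation}\label{eq:smallS}
|\{n\le X\text{ admissible}:\fS(n)<1/K\}|\ll(NX)^\eps(1+X/K).
\end{equation}
\end{proposition}
\begin{proof}
Fix a prime $p\mid N$. The localization $L_p$ has an orthogonal basis if $p$ is odd. If $p=2$, a Jordan splitting shows that some sublattice of index at most $2$ has one. So there are coordinates in which $Q=\sum a_iy_i^2$ and $\cC_p$ is a box $\prod(\nu_i+\Z_p)$, or possibly a union of two such boxes if $p=2$. Let $x=(x_i)$ be a point of a box with $Q(x)=n$.

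If $\nu_i\in\Z_p$, then $a_i\in\Z_p$, and we put $t_i:=\ord_p(a_ix_i^2)$. If $\nu_i\notin\Z_p$, let $p^{t_i}\Z_p$ be the ideal generated by the differences of $a_iy^2$ on $\nu_i+\Z_p$. Put $t:=\min t_i\ge0$ and
\[
J_i:=\begin{cases}\{y\in\Z_p:a_iy^2\in p^t\Z_p\}&\text{if }\nu_i\in\Z_p,\\ \nu_i+\Z_p&\text{otherwise.}\end{cases}
\]
The coset $\cC_p':=\prod J_i$ depends only on $t$ and the box. It contains $x$, and $Q\equiv n\pmod{p^t}$ on it. Each $J_i$ has index at most $p^{\lceil t/2\rceil}$, and at most $p^{\lfloor t/2\rfloor}$ if $t_i=t$. Hence $\cC'_p$ has index at most $p^{2t}$ in the box. If every $\nu_i$ is in $\Z_p$, then $t\le\ord_pn$. If some $\nu_i$ is not, then $t\le\ord_p(2a_i)\le\ord_pN$, because $2a_i$ is a second difference. In both cases $p^t$ divides the integer $2N^3n$.

Parametrize $J_i$ by $y_i=x_i+b_iz_i$ with $z_i\in\Z_p$, and put $\psi(z):=(Q(y)-n)/p^t$. This quadratic polynomial is $\Z_p$-valued, so $2\psi\in\Z_p[z]$, and $\psi(0)=0$. Say $t_1=t$. We claim that $\partial_1\psi(0)=2a_1x_1b_1/p^t$ has order at most $\ord_p2$. If $\nu_1\in\Z_p$, we may take $b_1=x_1$, and this is clear. Otherwise $b_1=1$ and $\ord_p(2x_1)\le0$. Then all the differences $a_1(2x_1z+z^2)$ lie in $2a_1x_1\Z_p$, so $\ord_p(2a_1x_1)\le t$, as claimed.

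For odd $p$, Lemma \ref{lem:modp} (1) and Hensel's lemma now show that the density of $\psi$ at $0$ is at least $1-1/p$. For $p=2$, Hensel's lemma applied to $2\psi$ gives a root $z_1$ for all $z_2,z_3\in2^5\Z_2$, so the density is at least $2^{-11}$.

Let $\cC'$ have the localizations $\cC'_p$ for $p\mid N$ and $L_p$ elsewhere, and let $k$ be the product of the powers $p^t$. Then (1) holds, and (2) follows from \eqref{eq:siegel}. There are at most two pairs for each $k$. There are $O((NX)^\eps)$ choices of $k$, since $k\le2N^3X$ and its prime factors divide $N$.

Finally, the definition of the densities gives $\fS(n)\ge k\fS'/[L:L']\ge\fS'/(2k)$. Thus $\fS(n)<1/K$ forces $k\gg K(NX)^{-\eps}$. Each pair serves at most $1+X/k$ values of $n$, which proves \eqref{eq:smallS}.
\end{proof}

\subsection{The number of admissible values}
Let $\cC$ be normalized, choose a basis of $L$, and put $\psi(z):=c(z_1e_1+z_2e_2+z_3e_3)$. This polynomial is integer-valued and is non-constant modulo every prime. Let $\fr$ be the product of the odd primes modulo which it has rank one. The Gram matrix of $2B$ has rank one modulo each of them. Hence $\fr^2\mid N$, and $\fr$ divides the determinant of $2B$ on every binary sublattice of $L$.

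\begin{lemma}\label{lem:admissible}
If $X\ge D^{1/4+\eps}$ and $X$ is large in terms of $\eps$, then $\cA(X)\gg2^{-\omega(\fr)}X/\log\log N$.
\end{lemma}
\begin{proof}
A number $\kappa+j>0$ with $j\in\Z$ is admissible if $j\in\psi(\Z_p^3)$ for all $p\mid N$. Some partial derivative of $2\psi\in\Z[z]$ is non-zero modulo $8$ at some integer point, for otherwise all values of $\psi$ would be even. By Hensel's lemma, $\psi(\Z_2^3)$ contains a class $j_0$ modulo $16$. Let $N'$ be the product of the odd primes dividing $N$. By Lemma \ref{lem:modp} (2) and the Chinese remainder theorem, there are $b\in\Z$ and signs $s_p$ such that it suffices to have
\[
j\equiv j_0\pmod{16},\qquad\gcd(j-b,N')=1,\qquad\Big(\frac{j-b}p\Big)=s_p\quad(p\mid\fr).
\]
The last two conditions have the indicator function
\[
2^{-\omega(\fr)}\sum_{d\mid\fr}\Big(\prod_{p\mid d}s_p\Big)\Big(\frac{j-b}d\Big)\sum_{k\mid\gcd(j-b,N')}\mu(k).
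\]
Sum this over $j\equiv j_0\pmod{16}$ in an interval of length $X$. For $d>1$ and fixed $k$, the sum over $j$ vanishes if $\gcd(k,d)>1$, and otherwise it is $O(\sqrt d\log d)$ by the P\'olya--Vinogradov inequality. Evaluating the terms with $d=1$, we obtain
\[
\cA(X)\ge2^{-\omega(\fr)}\frac{\varphi(N')}{16N'}X-O\big(\tau(N)N^{1/4}\log N\big),
\]
and the lemma follows.
\end{proof}

\section{The mean square of the cuspidal coefficients}\label{sec:variance}

In this section, we prove a localized form of Theorem \ref{thm:main} (1). Let $x_0\in V\otimes\R$, $R:=|x_0|$, and $0<P\le R/2$. A {\em weight} of radius $P$ about $x_0$ is a smooth real function $w$, supported in $|x-x_0|\le P$, whose derivatives of order $j$ in any unit directions are $O_j(P^{-j})$. Implied constants may depend on the constants in these bounds. Put
\[
r_w(n):=\sum_{x\in\cC,\ Q(x)=n}w(x),\qquad\sigma_w(t):=\frac{\sqrt t}{2\sqrt D}\int_{|\xi|=1}w(\sqrt t\,\xi)\,d\xi.
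\]
Thus $\sigma_w(t)\,dt$ is the image of the measure $D^{-1/2}w(x)\,dx$ under $Q$.

\begin{theorem}\label{thm:local}
If $\cC$ has integral differences and $P\ge1$, then
\[
\sum_n\big(r_w(n)-\sigma_w(n)\fS(n)\big)^2\ll_\eps(NR)^\eps\left(\frac{P^3}{\sqrt D}+P^2\right).
\]
\end{theorem}

Until the last step of the proof, we assume that $\cC$ is normalized and $P\ge1$. Fix a small $\delta>0$, and set
\[
T:=(NR)^\delta,\qquad\eta:=\frac PR,\qquad H:=PR,\qquad M:=\frac{P^2}{R\sqrt D},\qquad Z:=\frac{P^3}{\sqrt D}+P^2.
\]
We write $A\preccurlyeq A'$, or $A=O^*(A')$, if $|A|\ll_\delta T^{c}A'$ with an absolute constant $c$. This absorbs logarithms and divisor functions of numbers of size $(NR)^{O(1)}$. A quantity is {\em negligible} if it is $O((NR)^{-j})$ for every $j$.

\subsection{Archimedean factors}
For $u\ne0$, let $\Pi_u$ be the plane $Q(x+u)=Q(x)$, and put
\[
F(u):=\frac1{2|u|}\int_{\Pi_u}w(x)w(x+u)\,dx=\frac1{2|u|}\int_{u^\perp}w\Big(v-\frac u2\Big)w\Big(v+\frac u2\Big)\,dv.
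\]

\begin{lemma}\label{lem:arch}\leavevmode
\begin{enumerate}
\item The function $\sigma_w$ is supported in an interval of length $4H$, and $\sigma_w^{(j)}\ll MH^{-j}$.
\item We have $F(u)=0$ unless $|u|\le2P$ and $|B(u,x_0)|\le P|u|$. The derivatives of $F$ of order $j$ are $O(P^2|u|^{-1}(\eta|u|)^{-j})$.
\item We have $\int F=D\int\sigma_w^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The integrand vanishes unless $|\sqrt t-R|\le P$ and $\xi$ lies in a set of area $O(\eta^2)$. Each differentiation in $t$ costs a factor $O(1/(PR))$.

(2) If the integrand is non-zero, then $|u|\le2P$ and $|v-x_0|\le P$. Since $B(u,v)=0$, this gives the support. Near a given $u$, choose an orthonormal frame of $u^\perp$ which is smooth and homogeneous of degree $0$ in $u$, and integrate over the coordinates of $v$ in this frame. These coordinates are $O(R)$ and range over a set of area $O(P^2)$. The derivatives of $v\pm u/2$ in $u$ of order $j\ge1$ are $O(R|u|^{-j})$, and the chain rule gives the bound.

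(3) Both sides equal the limit, as $\theta\to0$, of $(2\theta)^{-1}\iint_{|Q(x)-Q(y)|<\theta}w(x)w(y)\,dx\,dy$. For the left-hand side put $y=x+u$. Then $x$ lies in a slab of thickness $\theta/|u|$ about $\Pi_u$, and dominated convergence applies because $1/|u|$ is locally integrable.
\end{proof}

\subsection{Pairs of vectors of equal norm}
The following asymptotic formula is the heart of the paper.

\begin{proposition}\label{prop:pairs}
We have $\sum_nr_w(n)^2=\sum_{q\ge1}\gamma(q)\int\sigma_w^2+O^*(Z)$.
\end{proposition}
\begin{proof}
The left-hand side is $\sum_{u\in L}S(u)$, where $S(u)$ is the sum of $w(x)w(x+u)$ over the $x\in\cC$ with $Q(x+u)=Q(x)$. By Lemma \ref{lem:count} (1), there are $O(Z)$ vectors $u\in L$ with $|u|\le2P$, and $S(0)\ll Z$.

We first sum over $x$. Let $u\ne0$, and put $L^u:=L\cap u^\perp$. The projection of $L$ to $\R u$ has spacing $d(u)/(2|u|)$, so
\begin{equation}\label{eq:covol}
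\covol L^u=2\sqrt D\,|u|/d(u).
\end{equation}
By \eqref{eq:linear}, the set $\cC\cap\Pi_u$ is a translate of $L^u$ if $d(u)\mid c(u)$, and it is empty otherwise. In view of Lemma \ref{lem:gauss}, the error in replacing the sum $S(u)$ by an integral is
\[
E(u):=S(u)-D^{-1/2}F(u)\sum_q\phi_q(u).
\]
We claim that
\begin{equation}\label{eq:E}
\sum_{u\ne0}|E(u)|\preccurlyeq Z.
\end{equation}
If $\lambda_2(L^u)\le P/T$, then $E(u)$ is negligible by Lemma \ref{lem:poisson}. Otherwise Lemma \ref{lem:count} (3) gives $E(u)\ll T(1+P/\lambda_1(L^u))$. In this case \eqref{eq:covol} also gives $\lambda_1(L^u)\le\ell_0$, where $\ell_0\asymp T\sqrt D/d_0$ and $d_0\Z=2B(L,L)$. The $u$ with $\lambda_1(L^u)>P$ contribute $O(TZ)$. For each remaining $u$, let $z_1$ be a shortest vector of $L^u$, and write $u=jz_2$ with $z_2$ primitive and $1\le j\le2P/|z_2|$. Ordering $z_1$ and $z_2$ by length, we find that
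\[
\sum_{u\ne0}|E(u)|\preccurlyeq Z+P^2W,\qquad W:=\sum_{z,z'}\frac1{|z||z'|},
\]
where $z,z'$ are orthogonal primitive vectors of $L$ with $|z|\le|z'|\le2P$ and $|z|\le\ell_0$.

Given $z$, Lemma \ref{lem:count} (2) and \eqref{eq:covol} show that there are $O(1+U^2d(z)/(\sqrt D|z|))$ choices of $z'$ with $|z'|\le U$. Summing over dyadic ranges gives
\[
W\ll\Big(1+\frac P{\sqrt D}\Big)\sum_z\frac{d(z)}{|z|^2}.
\]
Since $z$ is primitive, $d=d(z)$ divides $N$. We have $z\in L_d$ and $[L:L_d]\ge d/d_0$, and $Q\ge d/2$ on $L_d\setminus\{0\}$. By Lemma \ref{lem:count} (1), the $z$ with a given $d$ and with $|z|\asymp U\ll\ell_0$ contribute
\[
\ll\frac d{U^2}\Big(\frac{d_0U^3}{d\sqrt D}+\frac{U^2}d\Big)=\frac{d_0U}{\sqrt D}+1\ll T
\]
to the last sum. Hence $W\preccurlyeq1+P/\sqrt D$, and \eqref{eq:E} follows.

We next sum over $u$. By a smooth partition of unity, write $F=\sum_UF_U$, where $U\le4P$ runs over the numbers $2^j$ with $j\in\Z$, and $F_U$ is supported in $U/2\le|u|\le2U$. By Lemma \ref{lem:arch} (2), $F_U$ is supported in a symmetric convex body of volume $O(\eta U^3)$ inside the ball $|u|\le2U$, and its derivatives of order $j$ are $O(P^2U^{-1}(\eta U)^{-j})$. Put
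\[
E(q,U):=\sum_{u\in L}\phi_q(u)F_U(u)-\frac{\gamma(q)}{\sqrt D}\int F_U,\qquad Y_U:=\frac{\eta U}{T\sqrt D}.
\]

Suppose that $h(q)\le Y_U$. Then $\lambda_3(L_{q,k})\ll\eta U/T$ for all $k\mid q$, by Lemma \ref{lem:height} (2). Insert \eqref{eq:phi} and apply Lemma \ref{lem:poisson} to each $L_{q,k}$. As $\gamma(q)$ is the mean value of $\phi_q$, it follows that $E(q,U)$ is negligible. Since $h(q)\ge q_2/4$, there are only $(NR)^{O(1)}$ such pairs $(q,U)$.

Suppose that $h(q)>Y_U$. By Lemma \ref{lem:height} (1), the sum over $u$ in $E(q,U)$ vanishes unless $q\le8U^2$. For these $q$, Lemma \ref{lem:count} (1) and Lemma \ref{lem:height} (1), (3) give
\[
\sum_{k\mid q}k\sum_{u\in L_{q,k}}|F_U(u)|\preccurlyeq\frac{P^2}U\left(\frac{\eta U^3}{\sqrt D\,q_2h(q)}+\frac{U^2}{q_2}\right).
\]
By Lemma \ref{lem:gauss}, the first term on the right also bounds $\gamma(q)D^{-1/2}\int|F_U|$, for every $q$. Since $\sum_{q\le8U^2}1/q_2\preccurlyeq1$, Lemma \ref{lem:height} (4) yields
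\[
\sum_{h(q)>Y_U}|E(q,U)|\preccurlyeq\frac{P^2}U\left(\frac{\eta U^3}{\sqrt D\,Y_U}+U^2\right)\preccurlyeq P^2U.
\]
Summing over $U$, we obtain $D^{-1/2}\sum_{q,U}|E(q,U)|\preccurlyeq Z$. Together with \eqref{eq:E}, this shows that $\sum_uS(u)=D^{-1}\sum_q\gamma(q)\int F+O^*(Z)$. Lemma \ref{lem:arch} (3) completes the proof.
\end{proof}

\subsection{Comparison with the genus}
Put $Y:=M/T$, and define the real numbers
\[
\rho(n):=\sigma_w(n)\sum_{h(q)\le Y}\ \sideset{}{^*}\sum_bG(b/q)\,e\Big(-\frac{b(n-\kappa)}q\Big).
\]

\begin{proposition}\label{prop:dispersion}
We have $\sum_n(r_w(n)-\rho(n))^2\preccurlyeq Z$.
\end{proposition}
\begin{proof}
We claim that $\sum_n\rho(n)^2$ and $\sum_nr_w(n)\rho(n)$ both differ negligibly from $\sum_{h(q)\le Y}\gamma(q)\int\sigma_w^2$. If $Y<1/4$, all three vanish, so assume that $Y\ge1/4$.

We have $NY^2=64P^4/(RT)^2\ll H/T^2$, and in particular $H\gg T^2$. Two distinct fractions $b/q$ and $b'/q'$ occurring in $\rho$ differ modulo $1$ by at least
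\[
\frac1{Nq_2q_2'}\ge\frac1{16NY^2}\gg\frac{T^2}H.
\]
Expand $|\rho(n)|^2$ and apply Poisson summation in $n$. By Lemma \ref{lem:arch} (1), everything is negligible except the zero frequency in the terms with $b/q=b'/q'$. This proves the first half of the claim.

For the second half, we must evaluate
\[
\sum_{x\in\cC}w(x)\sigma_w(Q(x))\,e\Big(-\frac{b(Q(x)-\kappa)}q\Big)\qquad(h(q)\le Y).
\]
The exponential is constant on the cosets of $L_{q,q}$, and $\lambda_3(L_{q,q})\ll\sqrt D\,Y\le P/T$. The derivatives of $w(x)\sigma_w(Q(x))$ of order $j$ are $O(MP^{-j})$. By Lemma \ref{lem:poisson}, the sum differs negligibly from
\[
\overline{G(b/q)}\,D^{-1/2}\int w(x)\sigma_w(Q(x))\,dx=\overline{G(b/q)}\int\sigma_w^2,
\]
and the claim follows.

Now expand the square and use Proposition \ref{prop:pairs}. By Lemmas \ref{lem:height} (4) and \ref{lem:gauss},
\[
\sum_n(r_w(n)-\rho(n))^2=\sum_{h(q)>Y}\gamma(q)\int\sigma_w^2+O^*(Z)\preccurlyeq\frac{M^2H}Y+Z.
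\]
Since $MH=P^3/\sqrt D$, this is $O^*(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
First let $\cC$ be normalized. The discriminant, the heights $h(q)$, and the mean values of $e(b(Q(x)-n)/q)$ are determined by the local isometry classes of $\cC$. So $\rho$ does not change if $\cC$ is replaced by another coset in its proper genus, or if $w$ is rotated about the origin. Proposition \ref{prop:dispersion} holds uniformly for all these choices. Average over the rotations, and then over the proper classes with their usual weights. By Proposition \ref{prop:known} (1), the average of $r_w(n)$ is
\begin{equation}\label{eq:average}
\frac{r(n,\gen\cC)}{4\pi}\int_{|\xi|=1}w(\sqrt n\,\xi)\,d\xi=\sigma_w(n)\fS(n).
\end{equation}
By convexity, $\sum_n(\sigma_w(n)\fS(n)-\rho(n))^2\preccurlyeq Z$. The theorem follows from the triangle inequality, on taking $\delta$ small in terms of $\eps$.

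In general, divide $Q$ by the positive integer which normalizes $\cC$. By \eqref{eq:average}, the sum to be estimated is unchanged. So is $P^3/\sqrt D$, while $N$, $R$, and $P$ do not increase. If the new radius is at least $1$, we are done. If not, the support of any rotation of $w$ contains $O(1)$ points of any coset in the genus. The same argument with $\rho=0$ then bounds the sum by $O(1)$.
\end{proof}

\begin{corollary}\label{cor:variance}
Theorem \ref{thm:main} (1) holds.
\end{corollary}
\begin{proof}
For $n\le4$, every coset in the genus has $O(1)$ representations of $n$. For $R_0\ge2$, choose $O(1)$ weights, with $R_0\le|x_0|\le2R_0$ and $P=|x_0|/2$, whose sum is $1$ on the shell $R_0\le|x|\le2R_0$. By Theorem \ref{thm:local}, the range $R_0^2\le n\le4R_0^2$ contributes $O((NR_0)^\eps(R_0^3/\sqrt D+R_0^2))$. Now sum over dyadic $R_0\le\sqrt X$.
\end{proof}

\section{Representations above the threshold}\label{sec:above}

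In this section, we combine Theorem \ref{thm:local} with the subcosets of Proposition \ref{prop:subcosets}.

\begin{proof}[Proof of Theorem \ref{thm:caps}]
Call $n$ {\em missed} if it has no representation in the given cone. We first show that, for any $X>0$ and $0<s\le1$, the number of missed $n\le X$ with $\fS(n)\ge s$ is
\begin{equation}\label{eq:missed}
\ll1+(N(1+X))^\eps s^{-2}\eta^{-2}\sqrt{DX}.
\end{equation}
Put $X_0:=32D\eta^{-4}$. There are at most $1+\sqrt{XX_0}$ numbers $n\le\min(X,X_0)$, which is acceptable. Cover the remaining range by the intervals $R\le\sqrt n\le(1+\eta/8)R$, where $R=(1+\eta/8)^j\sqrt{X_0}\le\sqrt X$ and $j\ge0$.

For each such $R$ put $P:=\eta R/2$, so that $P\ge\sqrt{8D}\ge1$. Take a weight $w\ge0$ of radius $P$ about $R\xi_0$ which equals $1$ on the concentric ball of radius $P/2$. Its support lies in the cone, and $\sigma_w(n)\gg\eta^2R/\sqrt D$ throughout the interval. A missed $n$ has $r_w(n)=0$. Since $P^2\le P^3/\sqrt D$, Theorem \ref{thm:local} bounds the number of missed $n$ in the interval with $\fS(n)\ge s$ by a constant times
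\[
(NR)^\eps\,\frac{\eta^3R^3}{\sqrt D}\cdot\frac D{s^2\eta^4R^2}=(NR)^\eps\,\frac{R\sqrt D}{s^2\eta}.
\]
The values of $R$ add up to $O(\sqrt X/\eta)$, and \eqref{eq:missed} follows.

Now let $X\ge1$, and let $(\cC',k)$ be one of the pairs in Proposition \ref{prop:subcosets}. The discriminant of $(\cC',Q/k)$ is $D'=D[L:L']^2/k^3\le4Dk$. Hence
\[
D'\cdot\frac Xk\le4DX.
\]
Apply \eqref{eq:missed} to this coset, with $X/k$ in place of $X$ and $s\gg(NX)^{-\eps}$. If $n$ is missed by $\cC$, then $n/k$ is missed by $\cC'$. Summing over the $O((NX)^\eps)$ pairs proves the theorem.
\end{proof}

\begin{corollary}\label{cor:above}
Theorem \ref{thm:main} (2) holds. Moreover, let $X\ge\max(1,D)$ and $K:=(X/D)^{1/12}$. Then all but $O(X^{1+\eps}/K)$ admissible $n\le X$ satisfy
\[
|r(n,\cC)-r(n,\gen\cC)|\le r(n,\gen\cC)/K.
\]
\end{corollary}
\begin{proof}
The bound for the number of exceptions is Theorem \ref{thm:caps} with $\eta=1$. We have $m\ll\lambda_3(L)^2\ll D$. So for $X\ge D$ we obtain $\cA(X)-\cR(X)\ll X^\eps\sqrt{DX}$, while $\cA(X)\gg X^{1-\eps}$ for large $X$ by Lemma \ref{lem:admissible}. For bounded $X$ there is nothing to prove.

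For the last assertion, discard the $n$ with $n\le X/K$ or $\fS(n)<1/K$, using \eqref{eq:smallS}. The others have $r(n,\gen\cC)\gg K^{9/2}$. The sum in Theorem \ref{thm:main} (1) is $O(X^{1+\eps}K^6)$, and each remaining $n$ which violates the inequality contributes $\gg K^7$ to it.
\end{proof}

\section{Exceptions below the threshold and regular cosets}\label{sec:below}

We now turn to the other side of the threshold. All constants in this section are effective.

\begin{theorem}\label{thm:below}
Theorem \ref{thm:main} (3) holds.
\end{theorem}
\begin{proof}
Since $\cR(X)\le\cA(X)$, we may assume that $D$ is large. Take a basis of $L$ with $|e_i|=\lambda_i$. Put $L_0:=\Z e_1+\Z e_2$, and let $\Delta\asymp\lambda_1^2\lambda_2^2$ be the determinant of $2B$ on $L_0$. Recall that $\fr\mid\Delta$. By Lemma \ref{lem:admissible}, it suffices to show that
\begin{equation}\label{eq:goal}
2^{\omega(\fr)}\cR(X)\ll X(\log D)^{-1/2+\eps/2}.
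\end{equation}
Lemma \ref{lem:count} (3) gives
\[
\cR(X)\ll\sqrt X+\frac X{\sqrt\Delta}+\frac{X^{3/2}}{\sqrt D}.
\]
The first and last terms are smaller than $X$ by a fixed power of $D$, whereas $2^{\omega(\fr)}\le\tau(N)$. We also have $2^{\omega(\fr)}\ll\Delta^{1/4}$. This proves \eqref{eq:goal} when $\Delta\ge(\log D)^2$.

Suppose that $\Delta<(\log D)^2$. Then $\lambda_3^2\asymp D/\Delta\gg m+X$, so the points to be counted lie on $O(1)$ planes parallel to $L_0$. On one such plane, $Q(x)=\beta+Q(y)$, where $\beta$ is constant and $y$ is the orthogonal projection of $x$ to $\Q L_0$. Let $\chi:=\big(\frac{-4\Delta}{\cdot}\big)$, and let $p$ be a prime with $\chi(p)=-1$. Then $L_0\otimes\Z_p$ is unimodular and anisotropic. It contains $y$, because $4B(y,L_0)=4B(x,L_0)\subseteq\Z$. Hence $Q(y)\in\Z_p$ and $\ord_pQ(y)\ne1$. The integers $Q(x)-\kappa$ coming from this plane therefore avoid $p-1$ classes modulo $p^2$.

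We sieve an interval of length $X$ by these classes. The densities are $(p-1)/p^2$, and the remainder for a square-free product $d$ of the primes is at most $d$. The upper bound sieve \cite[Lemma 6.3]{IK}, with level $X^{1/4}$ and $z=X^{1/100}$, gives
\[
\cR(X)\ll X\prod_{p<z,\ \chi(p)=-1}\Big(1-\frac{p-1}{p^2}\Big)+\sqrt X\ll X\exp\Big(-\frac12\sum_{p<z,\ p\nmid2\Delta}\frac{1-\chi(p)}p\Big).
\]
As $\chi$ is non-principal, we have
\[
\sum_{p<z}\frac{\chi(p)}p=\log L\Big(1+\frac1{\log z},\chi\Big)+O(1)\le\log\log(4\Delta)+O(1),
\]
and the same upper bound holds for $\sum_{p\mid2\Delta}1/p$. Thus $\cR(X)\ll X\log(4\Delta)/\sqrt{\log X}$. Since $2^{\omega(\fr)}\log(4\Delta)\ll\Delta^{\eps/4}$, we obtain \eqref{eq:goal}.
\end{proof}

It remains to separate these exceptions from those which the spinor genus could explain.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $\eps<1/4$. Take $X=D^{1-\eps/2}$. For large $D$, Theorem \ref{thm:below} and Lemma \ref{lem:admissible} give at least $2D^{1-\eps}$ exceptions in $(m,m+X]$. They are all $O(D)$, and they have $r(n,\gen\cC)>0$. By Proposition \ref{prop:known} (3), it suffices to show that for each $t\mid N$ only $O(D^{1/2+\eps})$ of them satisfy $2a^2n=tj^2$ with $j\in\N$.

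Let $v$ be the denominator of $t/(2a^2)$, so that $j\ll\sqrt{vD}$. If $j_0$ is one solution, then every solution has $v\mid(j-j_0)(j+j_0)$, because the corresponding values of $n$ differ by an integer. Hence $j\equiv\pm j_0$ modulo some divisor $v'\ge\sqrt v$ of $v$. This leaves $O(\tau(v)\sqrt D)$ solutions, and $v\mid2N^2$. The first assertion follows.

A coset which is regular, is spinor regular, or has $f_\cC=0$ has no exception with $r(n,\spn^+\cC)>0$. Its discriminant is therefore bounded after normalization. There are finitely many classes of lattices $L$ of bounded discriminant with $2B(L,L)\subseteq\Z$. For each of them, \eqref{eq:integral} leaves finitely many choices of $\nu$ modulo $L$.
\end{proof}

\section{The Petersson norm of the cuspidal part}\label{sec:norm}

In this section, we return to the splitting \eqref{eq:split}. Write $g_\cC(z)=\sum_nb(n)e(nz)$, where $b(n)=r(n,\cC)-r(n,\gen\cC)$, and put $\Phi(z):=y^{3/2}|g_\cC(z)|^2$ and $N_1:=N^3$. By Proposition \ref{prop:known} (2), $\Phi$ is invariant under $\Gamma(N_1)$. It also has period $1$, because $n\in\kappa+\Z$. So it is invariant under $\Gamma_1(N_1)$. If $\Gamma\supseteq\pm\Gamma_1(N_1)$ is any subgroup of $\mathrm{SL}_2(\Z)$ which preserves $\Phi$, then unfolding gives
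\begin{equation}\label{eq:unfold}
I(X):=\sum_nb(n)^2\int_{1/X}^\infty e^{-4\pi ny}\frac{dy}{\sqrt y}=\int_{\Gamma\backslash\mathbb H}\Phi(z)\,\pi_X(z)\,\frac{dx\,dy}{y^2},
\end{equation}
where $\pi_X(z)$ is the number of $\alpha\in\Gamma_\infty\backslash\Gamma$ with $\operatorname{Im}\alpha z>1/X$.

\begin{proof}[Proof of Theorem \ref{thm:norm}]
There are finitely many normalized cosets of bounded discriminant, so we may assume that $N$ is large. Take $\Gamma=\pm\Gamma_1(N_1)$, whose index is $\asymp N_1^2$, and $X=N_1^7$. Write $z=\alpha_0z_0$, where $\alpha_0\in\mathrm{SL}_2(\Z)$ and $z_0$ is in the standard fundamental domain, and put $y_0:=\operatorname{Im}z_0$. Then $\pi_X(z)$ counts the coprime pairs $(c,d)$ which are congruent modulo $N_1$ to the bottom row of $\alpha_0$ and satisfy $|cz_0+d|^2<Xy_0$. This ellipse has area $\pi X$ and diameter $O(\sqrt{Xy_0})$. For $y_0\le2N_1$, M\"obius inversion gives
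\[
\pi_X(z)=\frac{\pi X}{N_1^2}\prod_{p\nmid N_1}(1-p^{-2})+O\big(\sqrt{XN_1}\log X\big)\gg\frac X{N_1^2}.
\]

The function $g_\cC^4$ is a cusp form of weight $6$ on $\Gamma(N_1)$. Hence at each cusp we may write
\[
\Phi(\alpha_0z_0)=y_0^{3/2}\Big|\sum_{j\ge1}c_j\,e\Big(\frac{jz_0}{4N_1}\Big)\Big|^2.
\]
Integrating term by term shows that the mass of $\Phi$ in the region $y_0>2N_1$ is at most $e^{-\pi}$ times its mass in $y_0>N_1$. So at least half of the total mass lies in $y_0\le2N_1$, and \eqref{eq:unfold} gives $X\|g_\cC\|^2\ll I(X)$. Every $n$ is at least $1/(2N^2)$. By Theorem \ref{thm:main} (1),
\[
I(X)\ll\sum_n\frac{b(n)^2}{\sqrt n}e^{-2\pi n/X}\ll(NX)^\eps\Big(N+\frac X{\sqrt D}+\sqrt X\Big).
\]
As $X=N^{21}$, this proves the upper bound.

Now let $\cC=L$ be a lattice. Then $Q$ is integer-valued and $m=0$, and we may take $\Gamma=\Gamma_0(N)$. Here $\pi_D(z)$ counts primitive vectors of $N\Z\times\Z$ in an ellipse of area $\pi D$, so $\pi_D(z)\ll1$ by Lemma \ref{lem:count} (2). Since $\Gamma$ has index $O(D^{1+\eps})$, it follows from \eqref{eq:unfold} that
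\[
D^{1+\eps}\|g_L\|^2\gg I(D)\gg D^{-1/2}\sum_{n\le D}b(n)^2.
\]
Fix a small $\delta>0$. For large $D$, Theorem \ref{thm:below} and Lemma \ref{lem:admissible} give $\gg D^{1-2\delta}$ exceptions $n\le D^{1-\delta}$. By \eqref{eq:smallS}, all but $O(D^{1-3\delta})$ of them have $n\ge D^{1-3\delta}$ and $\fS(n)\ge D^{-3\delta}$. For these, $|b(n)|=r(n,\gen L)\gg D^{-9\delta/2}$. Hence $\sum_{n\le D}b(n)^2\gg D^{1-11\delta}$. Since $\delta$ is arbitrary, the lower bound follows.
\end{proof}

\end{document}
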